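\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\logit}{logit}

\newtheorem{defn}{Definition}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{The double cap conjecture in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A subset of the unit sphere in $\R^n$ is {\em orthogonal-free} if it contains no two orthogonal vectors. Up to scaling, these are the independent sets of the faithful unit distance graph on the sphere of radius $1/\sqrt2$. In 1974 Witsenhausen asked for the largest measure of such a set, and Kalai conjectured that it is attained by two opposite caps of angular radius $\pi/4$.

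We prove this conjecture for all sufficiently large $n$, and show that the double cap is the only extremal set. One of the tools is an isoperimetric inequality for pairs of sets that avoid a single angle.
\end{abstract}

\section{Introduction}

\subsection{Background}

Two points of the sphere of radius $1/\sqrt2$ centered at the origin are at unit distance exactly when they are orthogonal. This sphere is a standard tool in the study of distance graphs. Alon and Kupavskii \cite{AK} use it to realize every $d$-colorable graph in $\R^{2d}$, and its independent sets are closely tied to lower bounds for the chromatic number $\chi(\R^n)$. We determine the largest measurable ones. It is convenient to pass to the unit sphere $S^{n-1}\subset\R^n$, with its uniform probability measure $\sigma$.

\begin{defn}
{\rm A set $A\subset S^{n-1}$ is} orthogonal-free {\rm if $\ip xy\ne0$ for all $x,y\in A$.}
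\end{defn}

\begin{defn}
{\rm For $e\in S^{n-1}$ put $C_e=\{x\in S^{n-1}:\ip xe>1/\sqrt2\}$. The set $C_e\cup C_{-e}$ is a} double cap.
\end{defn}

A double cap is orthogonal-free. Its measure is $2c_n$, where
$$c_n=\sigma(C_e)=(1+o(1))\sqrt{2/(\pi n)}\;2^{-n/2}.$$

\begin{prob}[H. Witsenhausen, \cite{Wi}]\label{prW}
Determine the largest measure of an orthogonal-free subset of $S^{n-1}$.
\end{prob}

The {\em double cap conjecture} of Kalai \cite{Ka} says that the answer is $2c_n$. Witsenhausen proved the upper bound $1/n$, which settles the case $n=2$. Frankl and Wilson \cite{FW} obtained an exponentially small bound, later improved by Raigorodskii \cite{Ra}. In small dimensions the upper bounds were lowered in \cite{DP,DOV,BKOV}. We know of no dimension $n\ge3$ in which the conjecture has been proved.

\subsection{The main results}

The first theorem solves Problem \ref{prW} in all but finitely many dimensions.

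\begin{thm}\label{main}
There is $n_0$ such that for $n\ge n_0$ every measurable orthogonal-free set $A\subset S^{n-1}$ satisfies $\sigma(A)\le 2c_n$. Equality holds only if $A$ differs from a double cap by a null set.
\end{thm}

We derive it from the following stability statement.

\begin{thm}\label{stab}
Let $n\ge n_0$, and let $A=-A$ be a compact orthogonal-free subset of $S^{n-1}$ with $\sigma(A)\ge c_n$. Then for some $e\in S^{n-1}$
$$
\sigma(A)\le 2c_n-\frac13\int_{C_e\setminus A}\min\Bigl\{1,\ n\Bigl(\ip xe-\frac1{\sqrt2}\Bigr)\Bigr\}\,d\sigma(x).
$$
\end{thm}

We do not compute $n_0$, and the conjecture remains open in small dimensions.

\subsection{More on sets that avoid one angle}

The proof uses two further results. The first says that, up to a constant factor, forbidding one angle between two sets is as restrictive as forbidding all smaller angles too. There is no additive error term, and this is what allows an exact answer.

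\begin{thm}\label{iso}
There is $c>0$ such that the following holds for all large $m$. Let $0<\theta\le\pi/2$ and $s=\theta\sqrt m$. If $U,V\subset S^m$ are compact and no point of $U$ makes angle $\theta$ with a point of $V$, then
$$
\sigma(U)\sigma(V)\le e^{-c(s+s^2)}\,(1-\sigma(U))(1-\sigma(V)).
$$
\end{thm}

The second locates almost all of a large orthogonal-free set.

\begin{prop}\label{rough}
For every $\gamma>0$ there is $\delta>0$ such that the following holds for all large $n$. For each compact orthogonal-free $A\subset S^{n-1}$ there is $e_0\in S^{n-1}$ with
$$
\sigma\bigl(\{x\in A:\ \bigl||\ip x{e_0}|-1/\sqrt2\bigr|\ge\gamma\}\bigr)\le 2^{-n/2}e^{-\delta n}.
$$
\end{prop}

\noindent\textbf{Remark.}
Proposition \ref{rough} already gives the bound $2^{-n/2+o(n)}$. Bounds of this type are the subject of recent work. Davies \cite{Da} proved that measurable sets avoiding distance 1 in $\R^n$ have density at most $(2+o(1))^{-n}$, and that $\chi(\R^n)\ge(2+o(1))^n$; see also the polynomial method of \cite{AKKR}. We claim no novelty for the exponential rate. The contribution of this paper is the exact value and the extremal set.

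Several of our arguments adapt known ideas. The widening of a forbidden interval in Lemma \ref{prod} is due to Frankl and R\"odl \cite{FR}. Pairs of spherical sets of measure about $e^{-m^{1/3}}$ were treated by Klartag and Regev \cite{KR}. Lemma \ref{several} uses the linear programming method for several distances from \cite{BNOV,OV}. Lemma \ref{reg} rests on the optimality condition of rate-distortion theory \cite{Cs}. Decomposing a measure at small entropy cost by Gaussian observations, as in Lemma \ref{hull}, follows Eldan \cite{El}.

\section{Proofs}

We write $\sigma$ for the uniform probability measure on any sphere or product of spheres, and call it {\em density} when the sphere is a slice of a larger one. The dimension is always large in terms of all fixed parameters. The letters $c,C$ and the symbol $O(\cdot)$ stand for absolute constants, unless stated otherwise.

On $S^{m-1}$, let $\varrho$ be the law of one coordinate and $N_\ell$ the dimension of the space of spherical harmonics of degree $\ell$. Let $G_\ell$ be the Gegenbauer polynomial with $G_\ell(1)=1$. The mean of a harmonic $f$ of degree $\ell$ over $\{u:\ip uv=s\}$ is $G_\ell(s)f(v)$, and
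\begin{equation}\label{geg}
\int G_\ell^2\,d\varrho=\frac1{N_\ell},\qquad
\int(1-s^2)(G_\ell')^2\,d\varrho=\frac{\ell(\ell+m-2)}{N_\ell}.
\end{equation}
For these and other standard facts about $G_\ell$ see \cite{Sz}. We write $\ip Tv=\{\ip uv:u\in T\}$ and $\logit p=\log\frac p{1-p}$.

\subsection{Proof of Theorem \ref{iso}}

Fix a large absolute constant $k$, and put $L=k/10^4$ and $I=[-k^{-1/2},k^{-1/2}]$. A {\em block} is a copy of $S^{k-1}$ or $S^k$.

\begin{lem}\label{block}
Let $T$ be a compact subset of a block. Then $\varrho(\ip Tv)\ge\sigma(T)$ for every $v$. If $v$ is a random point whose law is at most $2\sigma$, then
$$
\sigma(T)\le\frac1L\,\E\varrho(\ip Tv)+\Bigl(1-\frac1L\Bigr)\Pr(I\subset\ip Tv).
$$
\end{lem}

\begin{proof}
Let $t=\sigma(T)>0$, and let $g_v(s)$ be the density of $T$ on $\{u:\ip uv=s\}$. By the Cauchy--Schwarz inequality, $\varrho(\ip Tv)\ge t^2/\int g_v^2\,d\varrho\ge t$. For $\ell\ge1$ and $m\in\{k,k+1\}$ we have $N_\ell\ge\max\{k,\ell(\ell+m-2)\}$. So \eqref{geg} gives, for uniform $v$,
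$$
\E\int(g_v-t)^2d\varrho\le\frac{t(1-t)}k,\qquad \E\int(1-s^2)(g_v')^2d\varrho\le t(1-t).
$$

Suppose that $t\le1000/k$. Then $\int g_v^2\,d\varrho\le4004\,t/k$ with probability at least $3/4$ for uniform $v$, and hence at least $1/2$ for our $v$. Thus $\E\varrho(\ip Tv)\ge Lt$, which is enough.

Suppose that $t>1000/k$. On $I$ the density of $\varrho$ is at least $\sqrt k/5$. The inequality $\sup_If^2\le\frac2{|I|}\int_If^2+2|I|\int_I(f')^2$ therefore gives
$$\E\mathop{\rm ess\,sup}_I(g_v-t)^2\le 30\,t(1-t)/k$$
for uniform $v$. The set $\ip Tv$ is closed, so it contains $I$ whenever this supremum is less than $t^2$. For our $v$ it follows that $\Pr(I\subset\ip Tv)\ge1-60(1-t)/(kt)\ge t$. Both terms of the convex combination are thus at least $t$.
\end{proof}

Put $\psi(a)=e^{-a/(4\sqrt k)}$ for $0\le a\le1/2$, and $\psi(a)=e^a$ for $a>1/2$.

\begin{lem}\label{prod}
Let $U,V$ be compact subsets of a product of $M$ blocks, let $a_1,\dots,a_M\ge0$, and let $\alpha\le\beta$. If $\sum a_j\ip{u_j}{v_j}\notin[\alpha,\beta]$ for all $u\in U$, $v\in V$, then
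$$\sigma(U)\sigma(V)\le(e^\alpha+e^{-\beta})\prod_{j\le M}\psi(a_j).$$
\end{lem}

\begin{proof}
We use induction on $M$. If $M=0$ and both sets are nonempty, then $\alpha>0$ or $\beta<0$, and the claim holds.

For the step put $a=a_M$ and $Q=(e^\alpha+e^{-\beta})\prod_{j<M}\psi(a_j)$. Let $T_x$ be the set of last coordinates that extend $x$ to a point of $U$. Let $V_v$ be the slice of $V$ with last coordinate $v$. Define
$$U(v,s)=\{x:s\in\ip{T_x}v\},\qquad U^*(v)=\{x:I\subset\ip{T_x}v\}.$$
The pair $U(v,s),V_v$ avoids $[\alpha-as,\beta-as]$, and the pair $U^*(v),V_v$ avoids $[\alpha-a/\sqrt k,\beta+a/\sqrt k]$. By induction,
$$\sigma(U(v,s))\sigma(V_v)\le e^aQ,\qquad \sigma(U^*(v))\sigma(V_v)\le e^{-a/\sqrt k}Q.$$
Integrating the first inequality against $\varrho$ gives $\sigma(U)\sigma(V_v)\le e^aQ$ for all $v$. This proves the claim if $a>1/2$, or if $\sigma(V_v)\ge2\sigma(V)$ for some $v$.

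Otherwise apply Lemma \ref{block} to every $T_x$, with $v$ distributed proportionally to $\sigma(V_v)$. Since $L\ge8\sqrt k$, we get
$$\sigma(U)\sigma(V)\le\Bigl(\frac{e^a}L+\Bigl(1-\frac1L\Bigr)e^{-a/\sqrt k}\Bigr)Q\le\psi(a)Q.\qedhere$$
\end{proof}

\begin{lem}\label{frs}
There is $c_0>0$ such that, for large $m$, any two compact subsets of $S^{m-1}$ of measure at least $e^{-c_0m}$ realize every inner product $\tau\in[-c_0,c_0]$.
\end{lem}

\begin{proof}
Split the coordinates into $M$ groups of size $k$ or $k+1$. Write $x=M^{-1/2}(r_ju_j)_{j\le M}$ with unit vectors $u_j$. The function $(\frac1M\sum(r_j-1)^2)^{1/2}$ is 1-Lipschitz in $x$ and has mean square at most $3/k$. By concentration of measure, $\sum(r_j-1)^2\le4M/k$ outside a set of measure $e^{-cm}$.

So, if $c_0$ is small, there are radii $(r_j)$ and $(r_j')$ that satisfy this inequality and on which the first and the second set, respectively, have density at least $e^{-c_0m}/2$. Put $a_j=r_jr_j'/8$. Then $\sum r_jr'_j\ge M(1-8/k)$. The indices with $a_j>1/2$ have $\max(r_j,r_j')>2$, so they contribute at most $32M/k$ to this sum. Hence $\prod\psi(a_j)\le e^{-M/(40\sqrt k)}$.

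If $\tau$ is avoided, then Lemma \ref{prod} with $\alpha=\beta=\tau M/8$ gives
$$e^{-2c_0m}/4\le2e^{c_0M/8-M/(40\sqrt k)},$$
which is false for small $c_0$.
\end{proof}

We now prove the theorem. Fix a small $\eta>0$, then a small $\delta>0$, and put $\kappa=e^{-\delta m}$. Let $p=\sigma(U)$ and $q=\sigma(V)$, with $p\le q$. We have to show that
\begin{equation}\label{isogoal}
1-p-q\ge(e^{c(s+s^2)}-1)\,pq.
\end{equation}
Let $a(x)$ be the density of $U$ on the sphere of angular radius $\theta$ about $x$. Let $b(x)$ be the density of $V$ on the sphere of angular radius $\eta\theta$ about $x$. Then $\int a\,d\sigma=p$ and $\int b\,d\sigma=q$. By symmetry, uniform points on these two spheres can be coupled to make angle exactly $\theta$. Hence $a+b\le1$ everywhere.

Put $X=\{a\ge\kappa\}$ and $Y=\{b\ge\kappa\}$. We claim that any $x\in X$ and $y\in Y$ make an angle greater than $\eta^2\theta$. Suppose not. Take a 2-plane containing $x,y$, and unit vectors $x'\perp x$, $y'\perp y$ in it. The points of the two spheres have the form
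$$
u=x\cos\theta+(tx'+\sqrt{1-t^2}\,\omega)\sin\theta,\qquad
v=y\cos\eta\theta+(t'y'+\sqrt{1-t'^2}\,\omega')\sin\eta\theta,
$$
where $\omega,\omega'$ are unit vectors orthogonal to the plane. As $\delta$ is small, we can fix $t,t'\in[-\eta,\eta]$ so that the sets of $\omega$ with $u\in U$ and of $\omega'$ with $v\in V$ have density at least $\kappa/2$. Now $\ip uv=\cos\theta+D_0+D_1\ip\omega{\omega'}$, where $D_0=O(\eta^2\theta^2)$ and $D_1\ge\eta\theta^2/3$ do not depend on $\omega,\omega'$. By Lemma \ref{frs} we can make $\ip uv=\cos\theta$, a contradiction.

Take $c$ so small that $e^{c(s+s^2)}\le1/(4\kappa)$ for all $\theta\le\pi/2$. If $q<2\kappa$, then \eqref{isogoal} is clear. If $\sigma(X)<p/2$, then $p/2\le\int_{a<\kappa}a\,d\sigma\le\kappa(1-q)$, because $a$ vanishes on $V$. Again \eqref{isogoal} follows.

In the remaining case $\sigma(X)\ge p/2$ and $\sigma(Y)\ge q-\kappa\ge q/2$. Let $\Phi$ be the standard normal distribution function. The isoperimetric inequality on $S^m$, in its Gaussian form \cite{BL}, gives
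$$\Phi^{-1}(\sigma(X))+\Phi^{-1}(\sigma(Y))\le-\eta^2\theta\sqrt{m-1}.$$
The function $\logit\Phi(z)$ is odd and has derivative at least $(1+|z|)/3$. Therefore $\logit\sigma(X)+\logit\sigma(Y)\le-D$, where $D=c_1(s+s^2)$ and $c_1>0$ is absolute. Since $1-a-b$ is nonnegative, and at least $1/2$ outside $X\cup Y$, we get
$$
1-p-q\ge\frac{1-\sigma(X)-\sigma(Y)}2\ge\frac{e^D-1}2\,\sigma(X)\sigma(Y)\ge(e^{D/8}-1)\,pq.
$$
This proves Theorem \ref{iso}. \hfill$\Box$

\subsection{Proof of Proposition \ref{rough}}

Here is the plan. We pass to a slice of $A$ that avoids a whole interval of inner products. An entropy argument shows that this slice is dense near the boundary of some cap of radius about $\pi/4$. Theorem \ref{iso} then shows that all such caps have nearly the same axis.

\begin{lem}\label{several}
Fix an integer $J\ge1$ and $\theta_0>0$, and put $K=(5/4)^J$. Let $\theta_1,\dots,\theta_J\in[\theta_0,1/200]$ satisfy $\theta_{j+1}\le\theta_j/(4K)$. For large $m$, a measurable subset of $S^{m-1}$ with no two points at any of these angles has measure at most $e^{-Jm/10}$.
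\end{lem}

\begin{proof}
Put $\nu=m/2-1$. For $\theta\in[\theta_0,1/200]$ write $t=(\ell+\nu)\theta$ and $G=G_\ell(\cos\theta)$. We need three estimates.

{\bf (a)} {\em If $t\le\nu-1$, then $G>0$.} The function $u=G\sin^\nu\theta$ satisfies $u''=(\nu(\nu-1)\sin^{-2}\theta-(\ell+\nu)^2)u$. It starts at $0$ and is initially positive, so it stays positive and convex in this range.

{\bf (b)} {\em If $t\le\nu/4$, then $G\ge e^{-\nu/32}$.} Let $x_i$ be the zeros of $G_\ell$. Then $G=\prod(1-\frac{1-\cos\theta}{1-x_i})$, and each fraction is at most $1/2$ by (a). Also $\sum(1-x_i)^{-1}=G_\ell'(1)=\ell(\ell+2\nu)/(2\nu+1)$. Hence $G\ge e^{-t^2/(2\nu)}$.

{\bf (c)} {\em If $t\ge\nu-1$, then $|G|\le(3/4)^\nu$. If $t\ge K\nu$, then $|G|\le K^{-\nu}$.} The trigonometric polynomial $G^2\sin^{2\nu}\theta$ has degree $2\ell+2\nu$, and its mean modulus is at most $1/N_\ell$. So its maximum is at most $(4\ell+4\nu+1)/N_\ell$. Since $N_\ell\ge(2\ell+2\nu)\ell^{2\nu-1}/(2\nu)!$, this gives
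$$G^2\le\frac{3\,(2\nu)!}{\sin\theta\,(\ell\sin\theta)^{2\nu-1}}.$$
Now use $\ell\sin\theta\ge0.99t$, Stirling's formula and $2/(0.99e)<3/4$.

Put $q=(4/5)^\nu$ and $\lambda_\ell=\sum_jq^{j-1}G_\ell(\cos\theta_j)$. At most one index $j$ has $\nu-1<(\ell+\nu)\theta_j<K\nu$. All other terms are at least $-q^J$. The exceptional term is at least $-q^{j-1}(3/4)^\nu$. For $j=J$ this is at least $-q^J$, and for $j<J$ it is outweighed by the next term, by (b). Thus $\lambda_\ell\ge-Jq^J$ for all $\ell$, while $\lambda_0\ge1$.

If the set has measure $p$ and its indicator has harmonic components $f_\ell$, then $0=\sum\lambda_\ell\|f_\ell\|_2^2\ge p^2-Jq^Jp$. So $p\le Jq^J\le e^{-Jm/10}$.
\end{proof}

In the next two lemmas $\mu$ is a probability measure with bounded density on the unit ball of $\R^d$. We write $h$ for differential entropy, $I(\cdot\,;\cdot)$ for mutual information, and $\Var\mu$ for the trace of the covariance. Put
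$$\beta=d^{3/4},\qquad H(\mu)=h(\mu)-\beta\Var\mu=h(\mu)-o(d).$$
Call $\mu$, with mean $a$, {\em regular} if $\mu(\{x:|\ip{x-a}u|>t+1/d\})\le2e^{-\beta t^2}$ for all unit vectors $u$ and all $t>0$.

\begin{lem}\label{reg}
Every $\mu$ is a finite mixture $\sum q_i\mu_i$ of regular measures with $\sum q_iH(\mu_i)\ge H(\mu)-1$.
\end{lem}

\begin{proof}
For a probability measure $\pi$ on the unit ball put $Z_\pi(x)=\int e^{-\beta|x-y|^2}d\pi(y)$. By compactness, some $\pi$ maximizes $\int\log Z_\pi\,d\mu$. Perturbing $\pi$ towards a point mass shows that
$$
f(y):=\int e^{-\beta|x-y|^2}Z_\pi(x)^{-1}\,d\mu(x)\le1
$$
for $y$ in the ball. By projection onto the ball, this holds for all $y\in\R^d$. As $\int f\,d\pi=1$, we have $f=1$ almost everywhere with respect to $\pi$.

Let $(X,Y)$ have the law $e^{-\beta|x-y|^2}Z_\pi(x)^{-1}d\mu(x)\,d\pi(y)$, whose marginals are $\mu$ and $\pi$. The inequality $f(y+u/(2\beta))\le1$ reads
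$$\E(e^{\ip u{X-y}}\mid Y=y)\le e^{|u|^2/(4\beta)}.$$
So, given $Y=y$, the vector $X$ has mean $y$, and its deviation in any direction exceeds $t$ with probability at most $2e^{-\beta t^2}$. Comparing $\pi$ with the point mass at $\E X$, we obtain
$$I(X;Y)=-\beta\,\E|X-Y|^2-\int\log Z_\pi\,d\mu\le\beta\Var\mu-\beta\,\E|X-Y|^2.$$

Cut the ball into finitely many convex cells of diameter at most $1/d$. Let $\mu_i$ be the law of $X$ given that $Y$ lies in the $i$-th cell. These measures are regular. Their average entropy is at least $h(\mu)-I(X;Y)$, and their average variance is at most $\E|X-Y|^2+d^{-2}$.
\end{proof}

We use two published inequalities. The first is McCann's displacement concavity \cite{Mc}: two bounded random vectors with densities can be coupled so that $h((1-t)X_0+tX_1)\ge(1-t)h(X_0)+th(X_1)$. By induction, the same holds for any finite convex combination.

The second is due to Fathi \cite{Fa}. If $\mu_1$ is centered, then the squared quadratic transport distance between $\mu_1$ and $\mu_2$ is at most twice the sum of their entropies relative to the standard Gaussian measure. Expanding and rescaling gives the following form:
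\begin{equation}\label{fathi}
\begin{gathered}
\text{centered $X,Y$ with }h(X),h(Y)\ge\tfrac d2\log(2\pi er^2/d)\\
\text{can be coupled so that }\E\ip XY\ge r^2.
\end{gathered}
\end{equation}

\begin{lem}\label{hull}
Fix $w>0$ and let $\tau\le-w$. Let $B$ be a compact subset of the unit ball of $\R^d$ with $|\ip xy-\tau|\ge w$ for all $x,y\in B$. If $\mu$ is a regular measure on $B$ with mean $a$ and entropy $\frac d2\log(2\pi er^2/d)$, then $|a|^2-r^2\ge\tau-o(1)$ as $d\to\infty$.
\end{lem}

\begin{proof}
For $y\in B$ put $B_y=\{x\in B:\ip xy>\tau\}$. For measures on $B$ define $\|\nu-\mu\|=\max_y|\nu(B_y)-\mu(B_y)|$. Points of $B$ at distance less than $2w$ belong to the same sets $B_y$, so there are only finitely many such sets. Put $g=\beta w^2/2$ and $\kappa=g/(8d)$.

\medskip\noindent{\bf Claim.} {\em For every $j\ge0$ and every $\mu$ on $B$, regular or not, there is a random probability measure $\nu$ on $B$ with $\E\nu=\mu$ whose mean $p$ satisfies}
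$$
h(p)\ge H(\mu)-2j,\qquad \E\|\nu-\mu\|\le2je^{-g/16}+\frac{w^{-2}\Var\mu}{1+j\kappa\Var\mu/2}.
$$

For $j=0$ take the point mass at a random point $X$ with law $\mu$. If $X'$ is an independent copy, then $\E\|\nu-\mu\|\le\Pr(|X-X'|\ge2w)\le w^{-2}\Var\mu$.

Let $j\ge1$, and suppose first that $\mu$ is regular. Let $Z=X+W$, where $W$ is an independent Gaussian vector with covariance $(8/g)\mathrm{Id}$. Let $\mu_Z$ be the law of $X$ given $Z$. Jensen's inequality gives
$$\log\frac{d\mu_Z}{d\mu}(X)\le\frac g4+\frac g8\ip W{X-\E X}.$$
Given $X$, the last term is Gaussian with variance at most $g/2$. So the left-hand side exceeds $g/2$ with probability at most $e^{-g/16}$. By regularity, for each $y$ either $B_y$ or its complement has $\mu$-measure at most $e^{-g}$. It follows that
$$\E\|\mu_Z-\mu\|\le e^{-g/2}+e^{-g/16}\le2e^{-g/16}.$$
Linear estimation of $X$ from $Z$ gives $\E\Var\mu_Z\le\Var\mu/(1+\kappa\Var\mu)$.

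Let $Z'$ be the cube of a fine grid that contains $Z$, and let $Z''$ be a uniform point of this cube. If the grid is fine enough, then
$$\E\Var\mu_{Z'}\le\frac{\Var\mu}{1+\kappa\Var\mu/2},\qquad \frac d2\log\frac{\E|Z''-X|^2}{\E|W|^2}\le1.$$
Sample $Z'$, and then sample $\nu$ by applying the claim for $j-1$ to $\mu_{Z'}$. We have $\E\|\mu_{Z'}-\mu\|\le\E\|\mu_Z-\mu\|$ by convexity. The required bound on $\E\|\nu-\mu\|$ follows, since its last term is increasing and concave in $\Var\mu$.

For the entropy, note that $\E(\nu\mid Z')=\mu_{Z'}$, so $\E|Z''-p|^2\le\E|Z''-X|^2$ by Jensen's inequality. Also $h(Z'')\ge h(Z)$. Hence
$$I(p;Z')=I(p;Z'')\ge h(Z'')-h(Z''-p)\ge h(Z)-h(W)-1\ge I(X;Z')-1.$$
Therefore
$$h(p)=h(p\mid Z')+I(p;Z')\ge\E H(\mu_{Z'})-2(j-1)+I(X;Z')-1\ge H(\mu)-2j+1.$$

For a general $\mu$, apply this construction to the measures $\mu_i$ of Lemma \ref{reg}. Couple the resulting random measures $\nu_i$ so that $h(\sum q_ip_i)\ge\sum q_ih(p_i)$, and put $\nu=\sum q_i\nu_i$. This loses at most 1 more in entropy and preserves the other bound. The claim is proved.

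\medskip
Apply the claim to the given regular $\mu$ with $j=\lceil\sqrt d\,\rceil$. Then $h(p)\ge h(\mu)-o(d)$ and $\E\|\nu-\mu\|=o(1)$. By \eqref{fathi}, applied to $p-a$ and $a-p$, two copies $\nu,\nu'$ can be coupled so that
$$\E\ip p{p'}\le|a|^2-r^2+o(1).$$
By regularity, the inner product of two independent points with law $\mu$ is $|a|^2+o(1)>\tau$ with probability $1-o(1)$. Replacing $\mu\times\mu$ by $\nu\times\nu'$ changes the measure of $\{\ip xy>\tau\}$ by at most $\|\nu-\mu\|+\|\nu'-\mu\|$. Hence $\E\ip p{p'}=\E\iint\ip xy\,d\nu\,d\nu'\ge\tau-o(1)$.
\end{proof}

\begin{lem}\label{dense}
Fix a small $\zeta>0$. Let $A\subset S^{n-1}$ be compact and orthogonal-free, with $\sigma(A)\ge2^{-n/2}e^{-\zeta n}$. For large $n$ there are a subspace $E$ of codimension at most $3\zeta n$ and a vector $z\perp E$ with $|z|^2=1/2+O(\zeta)$ such that $A$ has density at least $e^{-O(\zeta)n}$ on $S^{n-1}\cap(z+E)$.
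\end{lem}

\begin{proof}
Put $m=\lfloor\zeta n\rfloor$ and $d=n-2m$. Write points as $(x,u_1,u_2)\in\R^d\times\R^m\times\R^m$. After a suitable rotation, found by averaging, half of $A$ has $|u_i|^2=\zeta+o(1)$ for $i=1,2$. So $A$ has density at least $\sigma(A)/2$ on a product of spheres with radii $R_0,R_1,R_2$, where $R_1^2,R_2^2=\zeta+o(1)$. We work in this product.

Put $J=\lceil10/\zeta\rceil$, $K=(5/4)^J$, and $\rho_j=10^{-6}\zeta(10K)^{-2j}$ for $j\le2J$. A point $(x,u_1,u_2)\in A$ {\em realizes} $\Delta$ in the first factor if there is $(x,v,u_2)\in A$ with $\ip{u_1}v=R_1^2-\Delta$. The second factor is treated in the same way. The point {\em fails} at scale $j$ in a factor if the values that it does not realize there fill more than a quarter of $[\rho_j,2\rho_j]$.

Fix a factor, $J$ of the scales, and one value $\Delta$ at each of them. By Lemma \ref{several}, applied in each fiber, the points of $A$ that realize none of these values have density at most $e^{-Jm/10}$. By Fubini's theorem, the points that fail at all $J$ scales have density at most $4^Je^{-Jm/10}=o(\sigma(A))$. So almost all of $A$ fails at fewer than $J$ scales in each factor, and hence at some scale it fails in neither. We can thus fix $j$, $u_1$, $u_2$ and a compact set $B_0\subset R_0S^{d-1}$ of density at least $\sigma(A)/(8J)$ with the following property: for $x\in B_0$, the point $(x,u_1,u_2)$ lies in $A$ and fails in neither factor at scale $j$.

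Let $x,y\in B_0$ and $|\Delta-3\rho_j|\le\rho_j/4$. Then $\Delta=\Delta_1+\Delta_2$, where $\Delta_1$ is realized in the first factor by the point over $x$, and $\Delta_2$ in the second factor by the point over $y$. Indeed, the values $\Delta_1$ with $\Delta_1,\Delta-\Delta_1\in[\rho_j,2\rho_j]$ form an interval of length at least $3\rho_j/4$, and those excluded have measure at most $\rho_j/2$. This gives two points of $A$ with inner product $\ip xy+R_1^2+R_2^2-\Delta$, which must be nonzero.

Consequently the set $B=\{tx/R_0:x\in B_0,\ 1-1/d\le t\le1\}$ satisfies the assumption of Lemma \ref{hull}, with $w=\rho_{2J}/5$ and some $\tau\in[-3\zeta,-\zeta]$. Its volume is at least $\sigma(A)/(16J)$ times that of the unit ball.

By Lemma \ref{reg} there is a regular $\mu$ on $B$ with $h(\mu)\ge\log\vol B-o(d)$. Its parameter $r$ satisfies $r^2\ge1/2-O(\zeta)$. Lemma \ref{hull} and the inequality $r^2\le\Var\mu\le1-|a|^2$ now give $|a|^2=1/2+O(\zeta)$.

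The part of $B$ with $|\ip{x-a}a|\le d^{-1/4}$ has $\mu$-measure $1-o(1)$. By the bound on $h(\mu)$, its volume is at least $e^{-o(d)}\vol B$. The corresponding zone of the sphere has measure at most $2^{-n/2}e^{O(\zeta)n}$. So $B_0$ has density at least $e^{-O(\zeta)n}$ on a section of this zone by a hyperplane orthogonal to $a$. Take $E=a^\perp\cap\R^d$, and let $z$ consist of the center of this section followed by $u_1,u_2$.
\end{proof}

We can now prove the proposition. Take $\delta=\zeta$ small in terms of $\gamma$. We may assume that Lemma \ref{dense} applies to $A$, since otherwise any $e_0$ works. It gives $E_0,z_0$, and we put $e_0=z_0/|z_0|$. Let $A'$ be the set in the proposition. If $\sigma(A')>2^{-n/2}e^{-\zeta n}$, then the lemma also gives $E_1,z_1$ for $A'$.

Put $E=E_0\cap E_1$. The component of a random point of either sphere in $E_i\cap E^\perp$ lies in a space of dimension at most $3\zeta n$. By concentration, it has length $O(\sqrt\zeta)$ outside a set of less than half the density given by the lemma. So there are $z_i'\perp E$ with $|z'_i-z_i|=O(\sqrt\zeta)$ such that $A$ and $A'$ have density at least $e^{-O(\zeta)n}$ on $S^{n-1}\cap(z_0'+E)$ and $S^{n-1}\cap(z_1'+E)$, respectively.

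Viewed in the unit sphere of $E$, these two slices avoid the inner product
$$t=-\frac{\ip{z_0'}{z_1'}}{\sqrt{(1-|z_0'|^2)(1-|z_1'|^2)}}=-2\ip{z_0}{z_1}+O(\sqrt\zeta).$$
Theorem \ref{iso}, with one set reflected if $t<0$, forces $|t|\ge1-O(\zeta)$. Thus $|\ip{z_0}{z_1}|=1/2+O(\sqrt\zeta)$. Since $e_0\perp E$, every point $x$ of the second slice has $|\ip x{e_0}|=1/\sqrt2+O(\sqrt\zeta)$. For small $\zeta$ this contradicts the definition of $A'$. \hfill$\Box$

\subsection{Proof of Theorem \ref{stab}}

We shall choose an axis $e$ and pay for each part of $A$ outside $C_e\cup C_{-e}$ with a part of the caps that $A$ misses. Points close to the caps and points far from them are treated separately.

Fix a small absolute constant $\eps>0$. For $y\in S^{n-1}$ let
$$S_y=\{x\in S^{n-1}:\ip xy=\sqrt{1-\eps^2}\},$$
a sphere of radius $\eps$. Let $\Lambda$ be the distribution function of a coordinate on $S^{n-2}$. Its density is proportional to $(1-s^2)^{(n-4)/2}$. The function $\Lambda$ is log-concave, and for $s\in[-3\eps/2,-\eps]$
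\begin{equation}\label{slope}
\frac{\Lambda'(s)}{\Lambda(s)}=(1+o(1))\frac{n|s|}{1-s^2}\le1.51\,\eps n.
\end{equation}

Let $y,y'$ make angle $2\phi$. The {\em height} of $x\in S_y$ is $\ip xv/\eps$, where $v$ is the unit tangent vector at $y$ that points away from $y'$. Heights in $S_{y'}$ are defined symmetrically. The open cap of radius $\pi/4$ about the midpoint of $y,y'$ contains exactly those points of $S_y$ and $S_{y'}$ whose height is less than
$$s(\phi)=\frac{\sqrt{1-\eps^2}\cos\phi-1/\sqrt2}{\eps\sin\phi}.$$
The next lemma says that this cap is locally optimal.

\begin{lem}\label{local}
Suppose that $s_0=s(\phi)\in[-3\eps/2,-\eps]$. Let $U\subset S_y$ and $V\subset S_{y'}$ be compact sets in which all heights are at most $s_0+\eps/10$. If no point of $U$ is orthogonal to a point of $V$, then $\sigma(U)\sigma(V)\le\Lambda(s_0)^2$.
\end{lem}

\begin{proof}
Let $x\in S_y$ and $x'\in S_{y'}$ have heights $s,s'$. Write their components orthogonal to $y$ and $y'$ as $\eps\sqrt{1-s^2}\,\omega$ and $-\eps\sqrt{1-s'^2}\,\omega'$, where $\omega,\omega'\in S^{n-3}$ make angle $\theta$. Then
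$$\ip x{x'}=-f(s,s')+\eps^2\sqrt{(1-s^2)(1-s'^2)}\,(1-\cos\theta),$$
where
$$f(s,s')=\eps\sqrt{1-\eps^2}\,(s+s')\sin2\phi-(1-\eps^2-\eps^2ss')\cos2\phi+\eps^2\sqrt{(1-s^2)(1-s'^2)}.$$
Here $\phi=\pi/4+O(\eps^2)$. The function $f$ is symmetric and vanishes at $(s_0,s_0)$. Its first partial derivatives there equal $A_1=\eps(1+O(\eps))$, and its second derivatives nearby are $O(\eps^2)$.

Put $K(s)=(s-s_0)-(s-s_0)^2/8$, an increasing function on $[-1,1]$. Let $p(s)$ and $q(s')$ be the densities of $U$ and $V$ at heights $s$ and $s'$. Suppose that both are positive and $K(s)+K(s')>0$. Then $s,s'$ are within $\eps/10$ of $s_0$, and so
$$A_1(K(s)+K(s'))\le f(s,s')\le\eps^2/4.$$
The two slices therefore avoid an angle $\theta\in(0,\pi/2]$ with $\theta^2\ge(K(s)+K(s'))/\eps$. Theorem \ref{iso} gives
\begin{equation}\label{layers}
\logit p(s)+\logit q(s')\le-c(z+z^2),\qquad z^2=\frac{n-3}\eps\,(K(s)+K(s')).
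\end{equation}

For real $t,t'$ define, with $\sup\emptyset=-\infty$,
$$P(t)=\sup\{K(s):\logit p(s)>t\},\qquad Q(t')=\sup\{K(s'):\logit q(s')>-t'\}.$$
Put $\lambda=\Lambda'(s_0)/\Lambda(s_0)$. By \eqref{slope} and \eqref{layers},
\begin{equation}\label{cost}
\lambda P(t)+\lambda Q(t')\le O(\eps^2)\min\{|t-t'|,|t-t'|^2\}.
\end{equation}

Maurey \cite{Ma} proved that the measure $\frac12e^{-|t|}dt$ has property $(\tau)$ for a cost that is at least $\frac1{36}\min\{|t|,t^2\}$. That is, the product of the means of $e^{f_1}$ and $e^{f_2}$ is at most 1 whenever $f_1(t)+f_2(t')\le\frac1{36}\min\{|t-t'|,|t-t'|^2\}$ for all $t,t'$. The logistic law is a 2-Lipschitz image of this measure, so it has the same property with $144$ in place of $36$. For a logistic variable $\xi$ and small $\eps$, \eqref{cost} thus yields $\E e^{\lambda P(\xi)}\,\E e^{\lambda Q(\xi)}\le1$.

If $s$ has distribution function $\Lambda$, then $K(s)$ has a log-concave density. Indeed, the logarithmic derivative of this density is
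$$\frac1{K'(s)}\Bigl(-\frac{(n-4)s}{1-s^2}+\frac1{4K'(s)}\Bigr),$$
which decreases in $s$. Hence $\Pr(K(s)\le u)\le\Lambda(s_0)e^{\lambda u}$ for all $u$. Since $p(s)=\Pr(\xi<\logit p(s))$, we get
$$\sigma(U)=\int p\,d\Lambda\le\Lambda(s_0)\,\E e^{\lambda P(\xi)}.$$
As $\xi$ is symmetric, also $\sigma(V)\le\Lambda(s_0)\,\E e^{\lambda Q(\xi)}$. It remains to multiply the two bounds.
\end{proof}

Define $\phi_0=\pi/4+O(\eps^2)$ by $s(\phi_0)=-3\eps/2$, and put $h_0=\eps^4$. For $e\in S^{n-1}$ let
$$A_e=\{x\in A:\ip xe\ge1/\sqrt2-h_0\}.$$
For a unit vector $p\perp e$ let $y(p)=e\cos\phi_0+p\sin\phi_0$.

Choose $p$ uniformly, and then choose $x$ uniformly in $S_{y(p)}$. Let $W$ be the density of $x$ with respect to $\sigma$, rescaled to equal 1 on the boundary of $C_e$. It depends only on $X=\ip xe$. On its support it is proportional to
$$\frac{(1-s^2)^{(n-4)/2}}{(1-X^2)^{(n-3)/2}},\qquad s=\frac{\sqrt{1-\eps^2}\cos\phi_0-X}{\eps\sin\phi_0}.$$
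For $X\ge1/\sqrt2-h_0$ in the support, the derivative of $\log W$ in $X$ is at most $-2.1n+1.5n$. Therefore
\begin{equation}\label{weight}
W\ge1\ \text{ on }A_e\setminus C_e,\qquad W\le e^{-n(X-1/\sqrt2)/2}\ \text{ on }C_e.
\end{equation}
Let $g_e=\mathbf 1_{A_e}/\max\{1,W\}$, and let $F_e(p)$ be the mean of $g_e$ over $S_{y(p)}$ divided by $\Lambda(s(\phi_0))$. Then
\begin{equation}\label{mass}
\int F_e\,d\sigma=\frac{\sigma(A_e\setminus C_e)+\int_{A\cap C_e}W\,d\sigma}{\int_{C_e}W\,d\sigma}.
\end{equation}
On $A_e\cap S_{y(p)}$ we have $s\le s(\phi_0)+2h_0/\eps$, so \eqref{slope} gives
\begin{equation}\label{Fmax}
F_e\le e^{3.1h_0n}.
\end{equation}
Finally, put $b(e)=\int F_e(p)^{n/(n-1)}\,p\,d\sigma(p)$, a vector in $e^\perp$.

\begin{lem}\label{near}
If $b(e)=0$, then $\sigma(A_e\setminus C_e)\le\int_{C_e\setminus A}W\,d\sigma$.
\end{lem}

\begin{proof}
Write $F=F_e$. We first show that if $p,p'$ make angle $\alpha<\pi/2$, then
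\begin{equation}\label{polar}
F(p)F(-p')\le e^{0.4n\alpha^2}\le(\cos\alpha)^{-(n-1)}.
\end{equation}
For $\alpha\ge4\eps^2$ this follows from \eqref{Fmax}.

Let $\alpha<4\eps^2$. The points $y(p)$ and $y(-p')$ make angle $2\phi$, where $\sin\phi=\sin\phi_0\cos(\alpha/2)$. Between $\phi$ and $\phi_0$ the derivative of $s(\cdot)$ is $-(1+O(\eps))/\eps$. Hence
$$0\le s(\phi)-s(\phi_0)\le\frac{1.01\,\alpha^2}{8\eps}.$$
The heights for this pair differ by $O(\alpha)$ from the coordinate $s$ used above. So on $A_e$ they are at most $s(\phi)+O(\eps^2)$, and Lemma \ref{local} applies. Together with \eqref{slope} it gives
$$F(p)F(-p')\le\Bigl(\frac{\Lambda(s(\phi))}{\Lambda(s(\phi_0))}\Bigr)^2\le\exp\Bigl(2\cdot1.51\,\eps n\cdot\frac{1.01\,\alpha^2}{8\eps}\Bigr),$$
which proves \eqref{polar}.

We now use the functional Santal\'o inequality in the form proved by Lehec \cite{Le}. It states that if $f_1,f_2\ge0$ are Borel functions on $\R^N$ with $f_1(x)f_2(y)\le e^{-\ip xy}$, and $f_1$ has barycenter $0$, then $\int f_1\int f_2\le(2\pi)^N$.

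On $e^\perp$, with $N=n-1$, put $f_1(rp)=\exp(-\frac12r^2F(p)^{-2/N})$ and $f_2(y)=f_1(-y)$. The first hypothesis follows from \eqref{polar} and the AM--GM inequality. The second is the condition $b(e)=0$. Both integrals equal $(2\pi)^{N/2}\int F\,d\sigma$. So $\int F\,d\sigma\le1$, and \eqref{mass} completes the proof.
\end{proof}

We turn to the far points.

\begin{lem}\label{far}
Fix $\delta>0$, and let $T=\{x\in A:|\ip xe|\le1/\sqrt2-h_0\}$. If $\sigma(T)\le2^{-n/2}e^{-\delta n}$ and $n$ is large, then
$$\sigma(\{y\notin A:\ \ip ye\ge1/\sqrt2+n^{-1/2}\})\ge2\sigma(T).$$
\end{lem}

\begin{proof}
Assume that $\sigma(T)>0$, and put $N=n-1$. Let $a(x)$ be the relative measure of $T$ in the cap of radius $n^{-2}$ about $x$. Let $a'(y)$ be the relative measure of the complement of $A$ in the cap of radius $n^{-1}$ about $y$. We first prove that
\begin{equation}\label{belt}
a'(y)\ge n^{-C}a(x)^{1/N}\quad\text{whenever }|\ip xy|\le n^{-2}.
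\end{equation}

Project the part of $T$ in the first cap centrally to the tangent space at $x$. We obtain a set $T'\subset x^\perp$ of volume at least $n^{-O(n)}a(x)$, within distance $2n^{-2}$ of the origin.

Let $Y$ be a compact set of unit vectors $p\perp x$ for which $\ip{T'}p$ has measure at most $l$, with $\sigma(Y)>0$. Choose $p_1,\dots,p_N\in Y$ whose determinant $D$ is largest in absolute value. The parallelepiped $\sum[-1,1]p_i$ contains $Y$, so $|D|\ge N^{-N/2}\sigma(Y)$. On the other hand, $|D|\vol T'\le l^N$. Hence $\sigma(Y)\le(l\sqrt N)^N/\vol T'$.

Let $Y_0$ be the cap of radius $(1-4/n)/n$, in the unit sphere of $x^\perp$, about the direction of the projection of $y$. Its measure is at least $n^{-O(n)}$. So for half of all $p\in Y_0$ the set $\ip{T'}p$ has measure at least $n^{-O(1)}a(x)^{1/N}$. For $t\in\ip{T'}p$, the point $(p-tx)/\sqrt{1+t^2}$ is orthogonal to a point of $T$, so it is not in $A$. It lies in the cap of radius $1/n$ about $y$, whose measure is $O(\sigma(Y_0))$. This proves \eqref{belt}.

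Next let $U\subset S^{n-2}$ be compact and nonempty, and let $0\le\rho<1$. We claim that
\begin{equation}\label{annulus}
\sigma(\{p:\ |\ip up-\rho|\le n^{-2}\text{ for some }u\in U\})\ge n^{-C}\min\{1,\ \sigma(U)\rho^{-(n-2)}\}.
\end{equation}
Write $\rho=\cos\theta$. A cap of radius $\psi\le\pi/2$ has measure $\sin^{n-2}\psi$ up to a polynomial factor, and $\sin(\psi+\theta)\ge\sin\psi/\cos\theta$ when $\psi+\theta\le\pi/2$. So, by the isoperimetric inequality, the closed $\theta$-neighborhood of $U$ satisfies the lower bound in \eqref{annulus}.

Move a uniform point of $S^{n-2}$ in a uniform direction by an angle $\chi$ that is uniform in $[0,\pi/2]$. The endpoint $p$ is again uniform. If the starting point makes angle $\psi\le\theta$ with some $u\in U$, then $\ip up=\cos\psi\cos\chi+t\sin\psi\sin\chi$, where $t$ is a coordinate of the random direction. This is within $n^{-2}$ of $\rho$ with probability at least $n^{-O(1)}$. Thus \eqref{annulus} holds.

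Since $\int_0^1\sigma(\{a\ge\alpha\})\,d\alpha=\sigma(T)$, there is $\alpha\in(0,1]$ such that $X=\{a\ge\alpha\}$ satisfies
$$\sqrt\alpha\,\sigma(X)\ge\sigma(T)/2.$$
The set $X$ is symmetric. So for some $x_0\in(0,1/\sqrt2-h_0/2]$ its section $U$ at $\ip xe=x_0$ has density at least $n^{-1/2}\sigma(X)(1-x_0^2)^{-(n-3)/2}$.

Consider the zone $2n^{-1/2}\le\ip ye-1/\sqrt2\le3n^{-1/2}$, which has measure $2^{-n/2-o(n)}$. On each of its sections $\ip ye=y_0$, apply \eqref{annulus} to $-U$ with
$$\rho=\frac{x_0y_0}{\sqrt{(1-x_0^2)(1-y_0^2)}}=(1+o(1))\frac{x_0}{\sqrt{1-x_0^2}}.$$
As $x_0^{-n}\ge2^{n/2}e^{h_0n/2}$, the points $y$ of the zone with $|\ip xy|\le n^{-2}$ for some $x\in X$ have measure at least $e^{-o(n)}\min\{2^{-n/2},\sigma(X)e^{h_0n/2}\}$. Integrating \eqref{belt} over them shows that the measure in the lemma is at least
$$e^{-o(n)}\min\{\alpha^{1/N}2^{-n/2},\ \alpha^{1/N}\sigma(X)e^{h_0n/2}\}.$$
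The second term is at least $\sigma(T)e^{h_0n/2}/2$. The first is at least $c\,\sigma(T)e^{\delta n/2}$, because $\alpha\ge\sigma(T)^2/4$ and $\sigma(T)\le2^{-n/2}e^{-\delta n}$.
\end{proof}

It remains to choose $e$. Put $\eta=h_0/10$ and $\gamma=\eta^3$, and take $e_0$ and $\delta$ from Proposition \ref{rough}. For every $e$ within angle $\eta$ of $e_0$, the set $T$ of Lemma \ref{far} lies in the exceptional set of that proposition. So Lemma \ref{far} applies to all these $e$.

The tangent vector field $b(e)$ is continuous, by \eqref{Fmax} and the continuity of rotations in $L^1$. We show that it points inwards on the boundary of the cap of radius $\eta$ about $e_0$. Let $e=e_0\cos\eta+v\sin\eta$ with a unit vector $v\perp e_0$. The inward unit tangent vector at $e$ is $\xi=e_0\sin\eta-v\cos\eta$.

Call $x\in A$ {\em typical} if $|\ip x{e_0}-1/\sqrt2|\le\gamma$ and $|\ip xv|\le\eta/10$. The points of the sphere that satisfy the first condition but not the second have measure at most $(1/2+2\gamma-\eta^2/100)^{(n-2)/2}=o(c_n)$. Hence the points of $A$ with $\ip x{e_0}>0$ that are not typical have measure $o(c_n)$, and the typical points have measure at least $c_n/3$.

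A typical point lies in $A_e\setminus C_e$ and has $\ip x\xi\ge\eta/2$. Thus $g_eW=1$ at typical points, while $g_eW\le\mathbf 1_{A_e}$ everywhere. Given $x$, the vector $p$ in the definition of $W$ is uniform on a sphere of angular radius $O(\eps)$ about the direction of the projection of $x$ to $e^\perp$. So for typical $x$ we have $\ip p\xi\ge\eta/4$ with probability $1-o(1)$.

It follows that $\int F_e\,d\sigma\ge1/3$, and that all but a fraction $o(1)$ of this integral comes from $\{\ip p\xi\ge\eta/4\}$. Using Jensen's inequality on this set and \eqref{Fmax} outside it, we get
$$\ip{b(e)}\xi\ge(\eta/8-o(1))\int F_e\,d\sigma>0.$$
By Brouwer's theorem, $b(e)=0$ for some $e$ within angle $\eta$ of $e_0$.

Fix this $e$. Lemma \ref{far} and \eqref{weight} give $\sigma(T)\le\int_{C_e\setminus A}(1-W)\,d\sigma$. Since $A=-A$, Lemma \ref{near} now yields
\begin{align*}
\sigma(A)&=2c_n-2\sigma(C_e\setminus A)+2\sigma(A_e\setminus C_e)+\sigma(T)\\
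&\le2c_n-\int_{C_e\setminus A}(1-W)\,d\sigma.
\end{align*}
Theorem \ref{stab} follows from \eqref{weight} and the inequality $1-e^{-z/2}\ge\min\{1,z\}/3$, valid for $z\ge0$. \hfill$\Box$

\subsection{Proof of Theorem \ref{main}}

Let $A$ be measurable and orthogonal-free, with $\sigma(A)\ge2c_n$. The set $A'=A\cup(-A)$ is also orthogonal-free. Take compact symmetric sets $A_j\subset A'$ with $\sigma(A_j)\to\sigma(A')$. Let $e_j$ be the axes given by Theorem \ref{stab}, and pass to a subsequence with $e_j\to e$. In the limit,
$$\sigma(A')\le2c_n-\frac13\int_{C_e\setminus A'}\min\{1,\ n(\ip xe-1/\sqrt2)\}\,d\sigma(x).$$
So $\sigma(A)=\sigma(A')=2c_n$, and $C_e\setminus A'$ is a null set. By symmetry $A'$ contains almost all of $C_e\cup C_{-e}$. Hence $A$ differs from this double cap by a null set. \hfill$\Box$

\section{Additional Problems}

The main remaining question is whether the restriction on the dimension can be dropped.

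\begin{prob}
Does Theorem \ref{main} hold for every $n\ge3$?
\end{prob}

Our argument relies on concentration of measure throughout, and it says nothing about $n=3$.

It is also natural to change the radius of the sphere. A radius between $1/2$ and $1/\sqrt2$ corresponds to an obtuse forbidden angle.

\begin{prob}
Fix $\theta\in(\pi/2,\pi)$. For large $n$, is a single open cap of diameter $\theta$ the largest subset of $S^{n-1}$ with no two points at angle $\theta$?
\end{prob}

Several of our steps seem to adapt to this case. The proof of Lemma \ref{far}, however, uses that the neighbors of a point form a great sphere.

\end{document}
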